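\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qt}{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\var}{\mathrm{var}}
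\newcommand{\fix}{\mathrm{fix}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\hD}{\widehat D}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}

\title[Singular families of tori]{Singular families of tori and the Kodaira problem in small algebraic codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Claudon constructed equivariant algebraic approximations of smooth K\"ahler families of tori. We remove the smoothness assumption. Over a projective base, arbitrary singular fibres and blow-ups are allowed, provided that the general fibre has algebraic codimension at most three. This bound is optimal. We deduce that a compact K\"ahler manifold $X$ has an algebraic approximation if $a(X)\ge\dim X-2$, or if $a(X)=\dim X-3$ and $X$ is not uniruled.
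\end{abstract}

\maketitle

\section{Introduction}

Kodaira's problem asks whether a compact K\"ahler manifold has arbitrarily small projective deformations. The answer is positive for surfaces \cite{Kod} and threefolds \cite{Lin3}. From dimension four on it is negative: Voisin \cite{V04} obtained counterexamples by blowing up subtori of a torus. Smooth families of tori nevertheless behave well. Building on \cite{CCE}, Claudon \cite{Cla} showed that such a family, if its total space is compact K\"ahler, can be deformed over its base so that a dense set of members have abelian fibres and a multisection. The deformation is equivariant under a given finite group, and these members are projective when the base is. His application, the projectivity of linear K\"ahler groups, has now been extended to all K\"ahler groups by Jiang and Li \cite{JL}.

The deformation theorem itself has been extended in two directions. Lin allowed arbitrary singular fibres for abelian fibrations over a curve \cite{Lin1} and, after \cite{CHL}, for elliptic fibrations over any projective base \cite{Lin2}. Hacon and Wang \cite[Theorem 1.4]{HW} treated canonical K\"ahler varieties fibred over a projective base, when a multiple of the canonical bundle comes from the base. Their hypothesis excludes blow-ups, and Voisin's examples show that blow-ups matter.

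\begin{qt}
For which tori can the smoothness assumption in Claudon's theorem be dropped altogether?
\end{qt}

We write $a(X)$ for the algebraic dimension and $\delta(X)=\dim X-a(X)$ for the \emph{algebraic codimension}. Unless stated otherwise, a \emph{fibration} is a surjective holomorphic map with connected fibres from a compact K\"ahler manifold to a projective manifold.

\begin{thm}\label{th:tori}
Let $f:X\to B$ be a fibration, equivariant under a finite group $\Gamma$. Assume that its very general fibre $F$ is bimeromorphic to a complex torus and that $\delta(F)\le3$. Then there exist a smooth proper family $\cX\to T$ over a polydisc, a holomorphic map $\cX\to B$ and a point $t_0\in T$ such that:
\begin{enumerate}[$(i)$]
\item $\Gamma$ acts on $\cX$ over $T$, and $\cX\to B$ is equivariant;
\item $\cX_{t_0}\to B$ is equivariantly isomorphic to $f$;
\item the set of $t\in T$ such that $\cX_t$ is projective is dense.
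\end{enumerate}
\end{thm}

The theorem covers all tori of dimension at most three, and abelian varieties of any dimension. Nothing is assumed about the special fibres. The two restrictions that are absent from \cite{Cla} are forced. The theorem fails for $\delta(F)=4$, and Claudon's statement over a non-projective base fails already for non-smooth elliptic fibrations (Paragraph \ref{ss:examples}).

In small relative dimension the fibres need not be tori.

\begin{thm}\label{th:small}
The conclusion of Theorem \ref{th:tori} holds for every equivariant fibration whose general fibre has dimension at most two, or is a non-uniruled threefold. In these cases the projective members are dense in the whole space of small equivariant deformations of $X$ over $B$.
\end{thm}

\begin{cor}\label{cor:main}
Let $X$ be a compact K\"ahler manifold with an action of a finite group. Assume that $\delta(X)\le2$, or that $\delta(X)=3$ and $X$ is not uniruled. Then $X$ has an equivariant deformation over a polydisc in which the projective fibres are dense.
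\end{cor}

\begin{proof}
Apply Theorem \ref{th:small} to an equivariant holomorphic model $X'\to B$ of the algebraic reduction. The deformation of $X'$ descends to $X$ by Lemma \ref{lem:descent}.
\end{proof}

The case $\delta(X)=1$ is the main theorem of \cite{Lin2}. For $\delta(X)=4$ there are non-uniruled counterexamples in every dimension at least four. One would like to have the corollary for all $X$ with $\delta(X)\le3$, and we fall short of this in one case. When the fibre of the algebraic reduction is a uniruled threefold, the question remains open here (for $\dim X=3$ it is settled in \cite{Lin3}).

Here is the method. As in \cite{Kod,Cla}, we reglue $X$ by translations in the fibres. The difficulty is that translation-invariant vector fields may have poles along singular fibres and exceptional divisors. Section \ref{sec:tori} shows that a closed $1$-form with coefficients in the homology of the fibres defines a deformation if, along each such divisor, it takes values in the fields without poles. It also shows that each divisor is algebraic transversally to those fields. Section \ref{sec:proj} produces suitable forms from the unipotent radical of the Mumford--Tate group, which acts trivially on everything algebraic. These forms split the extensions of Hodge structures. There remains at most one simple non-algebraic factor, which can be moved freely. Voisin's example has two isomorphic ones.

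Several ideas come from earlier work. The use of Galois covers, and the restriction to deformation classes that vanish along the modified locus, follow \cite{CHL,Lin2}. Proposition \ref{prop:poles} is a version for jets of Ueno's theorem on subvarieties of tori \cite[\S10]{Ue}, and is close in spirit to Dumitrescu's construction of Killing fields along the fibres of an algebraic reduction \cite{Du}. For K3 fibres we use Campana's isotriviality argument \cite{C06}, and deformations that are trivial near all curves as in \cite{Lin3}.

\section{Families of tori with singular fibres}\label{sec:tori}

Homology and cohomology have rational coefficients unless indicated, and \emph{polarizable} means polarizable over $\QQ$. Deformations of a fibration are always equivariant and keep the base fixed. Small deformations of a K\"ahler manifold are K\"ahler, so they are projective as soon as they are Moishezon.

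\subsection{Equivariant deformations}\label{ss:def}

Construct the Kuranishi family of $X$ with a $\Gamma$-invariant metric and restrict it to the fixed locus of $\Gamma$. Then take the fixed part of the relative Douady space of graphs of maps to $B$, near the graph of $f$. This gives a germ $(\Def(f),0)$ carrying a deformation of $f$. By Kuranishi's theorem, every equivariant fibration over $B$ which is $C^\infty$-close to $f$ is isomorphic to a member, and the parameter depends continuously on the fibration.

We call $f$ \emph{approximable} if $0$ is in the closure of the set of projective members. Equivalently, $f$ is a $C^\infty$-limit of equivariant fibrations with projective total space. Hence \emph{a limit of approximable fibrations is approximable}. By resolving $\Def(f)$ we can always use smooth parameter spaces.

Let $\Gamma'\to\Gamma$ be a surjection of finite groups with kernel $G$. A $\Gamma'$-equivariant fibration $f':X'\to B'$ is a \emph{Galois modification} of $f$ if there are compatible equivariant holomorphic maps $X'\to X$ and $B'\to B$ such that $X'/G\to X$ is bimeromorphic. Any generically finite cover of $B$ or of $X$ is dominated by one: take a Galois closure over the quotient by $\Gamma$, and then equivariant resolutions.

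\begin{lem}\label{lem:descent}
A small deformation of $f'$ induces a deformation of $f$, with bimeromorphic maps $X'_t/G\to X_t$. In particular $f$ is approximable if $f'$ is.
\end{lem}

\begin{proof}
The quotient of the family by $G$ is a flat deformation of $X'/G$. This space has rational singularities, so $q:X'/G\to X$ satisfies $q_*\cO=\cO$ and $R^1q_*\cO=0$. A deformation of the source of such a map induces a deformation of the target and of the map (\cite[Theorem 2.1]{Ran}, \cite[11.4]{KM}). The action of $\Gamma$ and the map to $B$ descend by the rigidity lemma. Finally $X_t$ is Moishezon if $X'_t$ is projective.
\end{proof}

\subsection{The variation of Hodge structure}\label{ss:vhs}

Until the end of Paragraph \ref{ss:torsor}, the general fibre $F$ is bimeromorphic to a torus of dimension $g$. This property is stable under deformation, since it says that the Albanese map has degree one.

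Over a Zariski open set $B^\circ\subset B$, the groups $H_1(F)$ form a variation of Hodge structure $H$ of types $(-1,0)$ and $(0,-1)$. We put $\cF^0=H^{0,-1}$. A K\"ahler class polarizes $H$ over $\RR$. By the theorems of semisimplicity and of the fixed part \cite{D71,D87}, we have a decomposition of variations
\[
H=H_\var\oplus H_\fix ,
\]
where $H_\fix$ consists of the vectors with finite monodromy orbit. After a base change we may assume that $H_\fix$ is constant. It is then a Hodge substructure of $H_1(X)$ with quotient $H_1(B)$, and $H_\var$ maps to zero in $H_1(X)$.

Let $K_b\subset H_b$ be the smallest Hodge substructure with polarizable quotient. Its rank is twice the algebraic codimension of the fibre over $b$.

\begin{lem}\label{lem:rank}
For very general $b$, the space $K_b$ is the fibre of a subvariation $K$, and $H/K$ is polarizable. If $K$ has rank at most $6$, then $H_\var$ is polarizable, and a composition series of $H_\fix$ has at most one non-polarizable factor.
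\end{lem}

\begin{proof}
At a very general point, every rational Hodge tensor remains Hodge on the universal cover of $B^\circ$. As $K_b$ is canonical, it defines a subvariation. Monodromy preserves the rational alternating forms of type $(1,1)$ on $H_b/K_b$, as well as a lattice and a Euclidean norm on the space of these forms. It thus acts on them through a finite group, and averaging gives a polarization of $H/K$.

Suppose that $K$ has rank at most $6$. The non-polarizable factors of $H_\fix$ occur in $K_b$ and have rank at least $4$, so there is at most one.

Suppose that an isotypic component $H_0$ of the local system $H_\var$ is not polarizable. Then $K\cap H_0\ne0$. The invariant alternating forms on $H_0$ form a Hodge structure containing a real polarization. It is not purely of type $(1,1)$, since nearby rational forms would then be polarizations. So $H_0$ has a non-zero flat endomorphism of type $(-1,1)$. Its image is a flat subbundle of $H_0^{-1,0}$, and is therefore unitary.

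The complex constituents of $K\cap H_0$ are $d$ Galois conjugate local systems, each of rank $r$ and multiplicity $m$. Each underlies a polarized complex variation \cite{D87}. One is unitary, but not all are, since the monodromy is integral and infinite. Hence $d\ge2$ and $r\ge2$. A unitary constituent has a single Hodge type, so $m\ge2$ if it is isomorphic to its complex conjugate. If it is not, the trace field is not totally real. That field is then a CM field, because in every embedding complex conjugation of traces is induced by $\gamma\mapsto\gamma^{-1}$. So both the unitary and the non-unitary constituents come in pairs, and $d\ge4$. In either case $drm\ge8$, a contradiction.
\end{proof}

Assume from now on that $H_\var$ is polarizable. We use two splittings $H=H'\oplus V$:
\begin{enumerate}[(I)]
\item $H'=H_\var$ and $V=H_\fix$;
\item $H'=H$ and $V=0$, when $H$ is polarizable.
\end{enumerate}
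Fix a $\Gamma$-invariant polarization $\lambda$ of $H'$, extended by zero on $V$. We also regard it as a class in $H^2(F)$.

Over $B^\circ$, the relative Albanese reduction of $X$ is a smooth family of tori. Let $J$ be its family of subgroups of translations with homology $H'$. These families have compactifications in Fujiki's class $\mathcal C$ \cite{F83,C85}. The action $\mu:X\times_BJ\dto X$ is meromorphic, and so is a difference map $X\times_BX\dto J$ inducing a multiple of the projection $H\to H'$. Since $J$ has a section and projective fibres, it is algebraic \cite{C81}. By Gabber's lemma \cite{D85}, an abelian scheme over a Zariski open set extends to a semi-abelian scheme over an alteration. After a Galois modification we may therefore assume the following.
\begin{itemize}
\item The complement of $B^\circ$ is a simple normal crossing divisor, and $J$ extends to a semi-abelian scheme $\cG$ over $B$.
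\item There is a $\Gamma$-stable simple normal crossing divisor $\Sigma\subset X$ whose complement is an open subset of the Albanese family over $B^\circ$.
\end{itemize}

We recall the Hodge theory of $\cG$ (see \cite{FC}). The local monodromies of $H$ are unipotent. Let $\cH$ be Deligne's canonical extension of $H\otimes\cO$, on $B$ or on $X$. The form $\lambda$ identifies $\cF^0\cH'$ with the bundle of invariant $1$-forms of $\cG$. At a general point $b$ of a divisor of $B$, the invariants of the local monodromy form the mixed Hodge structure
\[
\Lambda_b=H_1(\cG_b)\oplus V .
\]
It satisfies $\cF^0W_{-2}=0$ and $\Lambda_b/W_{-2}=H_1(A_b)\oplus V$, where $A_b$ is the abelian quotient of $\cG_b$. The form $\lambda$ induces a polarization of $H_1(A_b)$.

\subsection{Regluing along flat vector fields}

Flat local sections of $H_\CC$ define commuting vertical holomorphic vector fields on $X\setminus\Sigma$, through the map from $H_\CC$ to the Lie algebra $H_\CC/\cF^0$.

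Let $D$ be a component of $\Sigma$, and $D^\circ$ the complement in $D$ of the other components. The flat sections of $H$ that are single-valued around $D$ form a local system $\Lambda_D$ on $D^\circ$. The bundle $\Lambda_D\otimes\cO$ is the kernel of the residue on $\cH|_{D^\circ}$. Let
\[
\cV_D\subset\Lambda_D\otimes\RR
\]
consist of the real sections whose vector field extends holomorphically across $D$. Laurent expansion shows that it is a local subsystem.

\begin{defi}
A form $\alpha\in H^0(X,\Omega^1_X\otimes\cH)$ is \emph{admissible} if $\nabla\alpha=0$ and, for every $D$, its pull-back to $D^\circ$ takes values in $\cV_D\otimes\cO$.
\end{defi}

\begin{prop}\label{prop:glue}
The small $\Gamma$-invariant admissible forms $\alpha$ parametrize a deformation $X_\alpha$ of $f$, holomorphic in $\bar\alpha$. Let $\psi$ be a holomorphic $1$-form on $X$, viewed also as a flat linear form on $H$. Then the class of $\psi+\langle\psi,\bar\alpha\rangle$ has type $(1,0)$ on $X_\alpha$. The same holds for holomorphic $1$-forms on a general fibre $F$ and its deformation $F_\alpha$.
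\end{prop}

\begin{proof}
Take a polydisc centred at $x\in X$, with coordinates $z_i$ adapted to $\Sigma$. In a canonical frame, $\nabla=d+\sum N_i\,dz_i/z_i$ with constant commuting nilpotent matrices $N_i$. Put $\cE=\sum z_i\partial/\partial z_i$ and $N=\sum N_i$. The operator $\cE+N$ is bijective on holomorphic sections vanishing at $x$. So there is a unique $h_x$ with $h_x(x)=0$ and $(\cE+N)h_x=\iota_\cE\alpha$. The logarithmic form $\nabla h_x-\alpha$ is closed and killed by $\iota_\cE$. By Cartan's formula, its coefficients in the frame $dz_i/z_i$ are killed by $\cE+N$. They vanish at $x$, hence
\[
\nabla h_x=\alpha,\qquad h_x(x)=0 .
\]
These two conditions characterize $h_x$.

Let $D$ be a component through $x$. Since $\alpha$ has no residue, $h_x|_D$ lies in the canonical extension of $\Lambda_D\otimes\cO$. By admissibility, its image modulo the canonical extension of $\cV_D\otimes\cO$ is flat. This image vanishes at $x$, so it is zero. It follows that, on the overlap of two such polydiscs, the flat section $h_x-h_y$ lies in $\cV_D\otimes\CC$ along every $D$. As $\cV_D$ is real, the same is true of
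\[
v_{xy}=\bar h_x-\bar h_y .
\]
The vector field $v_{xy}$ is thus holomorphic outside codimension two, and hence on the whole overlap.

On a finite $\Gamma$-stable cover, the $v_{xy}$ form an invariant cocycle of commuting vertical fields. For small $\alpha$, their flows satisfy the cocycle condition on a slightly smaller cover. We define $X_\alpha$ by gluing the chart $y$ to the chart $x$ through $\exp(v_{xy})$.

The function $\psi(v_{xy})=\langle\psi,\bar h_x\rangle-\langle\psi,\bar h_y\rangle$ is locally constant. So the gluing maps preserve $\psi$ and add this constant to its local primitives. Thus $\psi$ defines a holomorphic form on $X_\alpha$, with the periods of $\psi+\langle\psi,\bar\alpha\rangle$. The argument on $F$ is the same.
\end{proof}

\begin{rem}\label{rem:base}
Suppose that $\alpha$ is pulled back from $B^\circ$. It is then holomorphic on $B$, as one sees on local slices on which $f$ reads $(z,y)\mapsto(z^e,y)$. So it has primitives $h_b$ with $h_b(b)=0$ on small neighbourhoods $U_b\subset B$. Choose $U_b$ so small that $f^{-1}(U_b)$ is covered by polydiscs centred on $f^{-1}(b)$. On these, $f^*h_b=h_x$. We may therefore perform the construction with the cover $(f^{-1}(U_b))$ and the fields $v_{bb'}=\bar h_b-\bar h_{b'}$. This deformation does not change $H$.
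\end{rem}

\subsection{Vector fields without poles}\label{ss:poles}

We say that $D$ is in \emph{good position} if $\Delta=f(D)$ is a divisor and $f$ is a submersion at the general point of $D$. To check admissibility along $D$, we can reduce to this case as follows.

Let $t$ be a coordinate on $\PP^1$, and let $D_1$ be the exceptional divisor of the blow-up of $D\times\{0\}$ in $X\times\PP^1$. Flatten the map to $B\times\PP^1$ by a modification of the base, and resolve. Then $D_1$ dominates a divisor, and it is in good position because $t$ has order one along it. Pull back $H$, $\cG$ and $\alpha$. If $(z,y)$ are coordinates on $X$ with $D=\{z=0\}$, then $(t,z/t,y)$ are coordinates at a general point of $D_1$. So the monodromies around $D$ and $D_1$ agree. A field $v$ without pole along $D_1$ has $v(z)$ and $v(y)$ bounded near a point of $D$, so $\cV_{D_1}\subset\cV_D$. Since $D_1$ dominates $D$, the condition along $D_1$ implies the one along $D$. The group $H_1(X)$ is unchanged.

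Let $D$ be in good position and let $b\in\Delta$ be general. A loop $\gamma$ in the fibre $D_b$ that stays where $f$ is submersive can be pushed to the nearby fibres. It defines an element $v_\gamma\in\Lambda_b$.

\begin{prop}\label{prop:poles}
There exist a compact K\"ahler manifold $\hD$, a surjection $\hD\to D$, and a fibration $p:\hD\to R$ onto a projective manifold over $\Delta$, with the following property. On suitable Zariski open sets, $p:\hD^\circ\to R^\circ$ is a differentiable fibre bundle. For a general fibre $Z$ of this bundle, the space
\[
P=\{v_\gamma\mid\gamma\in H_1(Z)\}\subset\Lambda_b
\]
is a mixed Hodge substructure contained in $\cV_D$.
\end{prop}

\begin{proof}
Choose rational functions $t,y_1,y_2,\dots$ on $B$ that are coordinates at a general point of $\Delta$, with $\Delta=\{t=0\}$ there. Choose meromorphic vertical fields $e_1,\dots,e_g$ on $X$ that form a basis of the translation-invariant fields on the general fibre. The dual relative forms $\eta_k$ are closed along the fibres. After rescaling by a power of $t$, the $\eta_k$ are holomorphic at the general point of $D$. Fix $n\ge1$ such that the fields $t^ne_k$ are holomorphic there too.

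Consider the jets modulo $t^n$ of the arcs $s$ in $X$, based at general points of $D$, such that $t\circ s=t$ and $y\circ s$ is constant. They are the jets of sections of $f$ over the curves $y=\mathrm{const}$. They form a Zariski open subset of a subvariety of a weighted projective bundle over $D$. Let $\hD$ be a K\"ahler resolution of this subvariety on which the algebraic reduction $p:\hD\to R$ is holomorphic. Each $Z$ lies in a fibre $\hD_b$ of $\hD\to\Delta$.

\smallskip
\emph{Periods.} A tangent vector to $\hD_b$ at $s$ is a vertical field along $s$, modulo $t^n$. Applying the $\eta_k$ to it gives a meromorphic relative $1$-form $\vartheta$ on $\hD/\Delta$, with values in $\mathbb E=(\CC[t]/t^n)^g$. If $G$ is a local primitive of $(\eta_k)$ along the fibres, then $\vartheta=d\Phi$, where $\Phi(s)=G\circ s\bmod t^n$. Consequently, for a loop $\gamma$ in $Z$,
\begin{equation}\label{eq:period}
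v_\gamma=\sum\pi_ke_k,\qquad(\pi_k)\equiv\int_\gamma\vartheta\pmod{t^n}.
\end{equation}
Here the periods $\pi_k$ of the $\eta_k$ are holomorphic near $b$, and the congruence is on the curve through $b$.

\smallskip
\emph{Absence of poles.} Work over this curve. Let $\mathbb E_0\subset\mathbb E$ be the subspace of those $w$ such that $\sum w_ke_k$ has no pole along the component of $D_b$ containing the image of $Z$. We claim that $\vartheta|_Z$ takes values in $\mathbb E_0$.

Split the linear coordinates on $\mathbb E$ as $(w',w'')$, so that the components $\vartheta'$ of $\vartheta$ form a maximal generically independent set. Near a general point $s\in Z$, the image of $\Phi$ is a graph $w''=\varphi(w')$. The partial derivatives of $\varphi$ of every order $\ge1$, composed with $\Phi$, are meromorphic functions on $\hD$. Indeed, they are obtained successively by expressing relative differentials in terms of $\vartheta'$. So they are constant along $Z$.

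Let $\zeta$ be tangent to $Z$ at $s$, and put $w=\vartheta(\zeta)$. At $\Phi(s)$ the directional derivative $\partial_{w'}\varphi$ equals $w''$, and all its derivatives vanish. Hence $\partial_{w'}\varphi=w''$ identically. This says that $w$ is in the image of $\vartheta$ at every jet near $s$. Along every arc near $s$, the field $\sum w_ke_k$ therefore agrees with a holomorphic field modulo the $t^ne_k$, and so is holomorphic. Thus $w\in\mathbb E_0$, which proves the claim.

By \eqref{eq:period}, $v_\gamma$ has no pole over the curve through $b$. Letting $Z$ vary, we find that it has no pole along $D$. Hence $P\subset\cV_D$.

\smallskip
\emph{Hodge structure.} The $V$-component of $v_\gamma$ is given by $H_1(Z)\to H_1(X)$, a morphism of mixed Hodge structures. For the $H'$-component, fix a local section of $f$ over the curve through $b$. The difference with this section is a meromorphic map from $X$, over a disc, to $J$. It sends each section through a general point of $D_b$ to a meromorphic section of $J$, which extends to the N\'eron model. So each component of $D_b$ maps meromorphically to a torsor under $\cG_b$. On homology this map gives a non-zero multiple of the $H'$-component of $v_\gamma$. Hence $P$ is the image of a morphism of mixed Hodge structures.
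\end{proof}

Let $P^\gr\subset H_1(A_b)\oplus V$ be the image of $P$ modulo $W_{-2}$. These spaces form a subvariation on $R^\circ$.

\begin{cor}\label{cor:criterion}
Let $\alpha\in H^0(X,\Omega^1_X\otimes\cF^0\cH)$ be closed. Its pull-back to $\hD^\circ$ takes values in $\Lambda_b\otimes\CC$. If its image modulo $W_{-2}$ takes values in $P^\gr_\CC$, then $\alpha$ satisfies the admissibility condition along $D$.
\end{cor}

\begin{proof}
The first assertion is the vanishing of the residue of $\nabla\alpha$. The map $\cF^0P\to\cF^0P^\gr$ is onto by strictness, and $\cF^0W_{-2}=0$. So $\alpha$ takes values in $P_\CC\subset\cV_D\otimes\CC$.
\end{proof}

\section{From admissible forms to projective deformations}\label{sec:proj}

\subsection{The Mumford--Tate radical}

Let $U$ be the pro-unipotent radical of the Tannakian group of all rational Hodge structures, polarizable or not. Let $\fu$ be its Lie algebra. The group $U$ acts on every Hodge structure $E$, compatibly with morphisms and tensor products, through the unipotent radical of the Mumford--Tate group of $E$. The action is trivial exactly when $E$ is semisimple. In particular \emph{$\fu$ kills every polarizable Hodge structure}.

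Let $N$ be Zariski open in a manifold of class $\mathcal C$. Then $H^k(N)$ carries a mixed Hodge structure, functorial for maps that extend meromorphically \cite{D71,F80}. Its lowest piece $W_kH^k(N)$ is the image of the cohomology of a smooth compactification. The $(k,0)$-part of this piece is the space of holomorphic $k$-forms on the compactification.

If $\cG$ is a semi-abelian scheme pulled back to $N$, with total space $\cG_N$, we put
\[
M(N,\cG)=W_2H^2(\cG_N)^-,
\]
where the sign denotes the $(-1)$-eigenspace of the inversion. This is a pure Hodge structure. When $\cG_N\to N$ is topologically locally trivial, the Leray spectral sequence identifies it with a subspace of $H^1(N,H^1(\cG_b))$.

Let $\sigma$ be a holomorphic $2$-form on $X$ vanishing on the general fibres. Define a $1$-form $\alpha_\sigma$ with values in $\cF^0H'$ by
\[
\lambda(\alpha_\sigma(\zeta),w)=\sigma(\zeta,w)\qquad(w\in H'_\CC).
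\]
Let $w$ be a smooth local section of $H_\CC$ on $B^\circ$. On the Albanese family, $\iota_w\sigma$ is holomorphic along the compact fibres, so it is pulled back from the base. Hence
\begin{equation}\label{eq:flow}
\exp(w)^*\sigma=\sigma+d(\iota_w\sigma).
\end{equation}
For $w$ flat and integral we have $\exp(w)=\mathrm{id}$, so $d(\iota_w\sigma)=0$. Thus $\sigma$ is invariant under all flat fields, and $\alpha_\sigma$ is a closed form pulled back from $B^\circ$.

The form $\mu^*\sigma$ is holomorphic on the manifold $X\times_B\cG$, since $\mu$ is meromorphic. Its mixed component along the zero section is $\lambda(\alpha_\sigma,\cdot)$. Therefore $\alpha_\sigma\in H^0(X,\Omega^1_X\otimes\cF^0\cH')$.

By the global invariant cycle theorem, there are classes $c\in H^2(X)$ with $c|_F=\lambda$. Fix one, and let $\xi\in\fu_\CC$. Since $\xi$ kills $\lambda$, the form $\sigma=(\xi c)^{2,0}$ vanishes on the fibres. In case (I), $\xi$ sends $H_1(X,\CC)$ into $V_\CC$, because $H_1(B)$ is polarizable. We then let $\chi$ be the component of $-\xi\in H^1(X)\otimes V_\CC$ in $H^{1,0}(X)\otimes\cF^0V$. In case (II) we put $\chi=0$.

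\begin{prop}\label{prop:adm}
The form $\alpha_\sigma+\chi$ is admissible.
\end{prop}

\begin{proof}
We may assume that $D$ is in good position, and we apply Corollary \ref{cor:criterion}. Let $\theta\in M(X,\cG)$ be the odd part of $\mu^*c$. Then $(\xi\theta)^{2,0}$ is the odd part of $\mu^*\sigma$, so its mixed component along the zero section is $\lambda(\alpha_\sigma,\cdot)$.

Pull $\theta$ back to $M(\hD^\circ,\cG)$. Up to shrinking and a finite \'etale cover, $\cG$ is a $\GG_m^r$-bundle over its abelian quotient $A$. By the Gysin sequence and weights, $M(\hD^\circ,A)\to M(\hD^\circ,\cG)$ is onto. Choose a lift $\theta_A$ of $\theta$, and use $\lambda$ to view it in $H^1(\hD^\circ,H_1(A))$. The form $(\xi\theta_A)^{2,0}$ then gives the image of $\alpha_\sigma$ in $H_1(A)$.

Choose also a rational retraction $\theta_V:H_1(X)\to V$, viewed in $H^1(X)\otimes V$. In case (I) we have $(\xi\otimes1)\theta_V=-\xi$.

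Push a loop $\gamma$ of $Z$ and a loop $\gamma'$ of $\cG_b$ to the nearby fibres. The value of $\theta$ on $\gamma\times\gamma'$ is then seen to be $\lambda(v_\gamma,\gamma')$. Hence
\begin{equation}\label{eq:onZ}
(\theta_A,\theta_V)(\gamma)=v_\gamma\bmod W_{-2}\ \in P^\gr .
\end{equation}

By semisimplicity and the theorem of the fixed part, $A$ is isogenous over $R^\circ$ to an orthogonal product $A_0\times A_1\times A_2$ with the following properties. The factor $A_0$ is constant, and
\[
P^\gr=P_0\oplus H_1(A_1),\qquad P_0\subset H_1(A_0)\oplus V,
\]
where $P_0$ is a constant Hodge substructure. It remains to examine two components.

By \eqref{eq:onZ}, the $A_2$-component of $\theta_A$ vanishes on $Z$. So it comes from $R^\circ$ and, by strictness, from $M(R^\circ,A_2)$. This Hodge structure is polarizable because $R$ is projective, so $\xi$ kills it. Thus $\alpha_\sigma$ has no component in $H_1(A_2)$.

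Let $\theta_0\in H^1(\hD)\otimes(H_1(A_0)\oplus V)$ be the constant component of $(\theta_A,\theta_V)$. Modulo $P_0$ it vanishes on $Z$, so it comes from $H^1(R)$. Therefore
\[
(\xi\otimes1)\theta_0\in H^1(\hD)\otimes P_{0,\CC}.
\]
As $\xi$ kills $H_1(A_0)$, it acts as $\xi\otimes1$ on $M(\hD^\circ,A_0)$. So the constant component of $\alpha_\sigma+\chi$ is the part of $(\xi\otimes1)\theta_0$ lying in $H^{1,0}(\hD)\otimes\cF^0$. It takes values in $P_{0,\CC}$.
\end{proof}

Suppose now, in case (I), that a composition series of $V$ has exactly one non-polarizable factor $S$. Then $S$ occurs exactly once in $H_1(X)$. So there is a largest Hodge substructure $N_0\subset H_1(X)$ not involving $S$, and a smallest one $N_1$ involving $S$. We have $N_1\subset V$. Put
\[
\fq=\Hom(H_1(X)/N_0,N_1)\subset\End H_1(X).
\]
If $V$ has no non-polarizable factor, put $\fq=0$.

\begin{lem}\label{lem:simple}
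Every $\chi\in\fq^{1,-1}\subset H^{1,0}(X)\otimes\cF^0V$ is admissible.
\end{lem}

\begin{proof}
Take $D$ in good position. If $H_1(\hD)$ maps into $N_0$, then $\chi$ vanishes on $\hD$. Otherwise its image in $H_1(X)$ involves $S$. The cokernel of $H_1(Z)\to H_1(\hD)$ is $H_1(R)$, which is polarizable. So the image of $H_1(Z)$ in $H_1(X)$ involves $S$. This image is the projection of $P^\gr$ to $V$, and hence $P^\gr$ involves $S$. As $H_1(A_b)$ is polarizable, $P^\gr\cap V$ involves $S$, and so contains $N_1$. Corollary \ref{cor:criterion} applies.
\end{proof}

\subsection{Deforming the fibres}

\begin{prop}\label{prop:fibres}
Assume that $K$ has rank at most $6$. Then $f$ has arbitrarily small deformations whose variation of Hodge structure is polarizable. In these deformations $K$ remains a subvariation and $H/K$ is unchanged.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rank} we may work in case (I), with $\fq$ as above. Let $\fp\subset\End H_1(X)$ be the sum of $\fq$ and the image of $\fu$. It is a $\Gamma$-stable Hodge substructure. It is also a Lie subalgebra, since $\fu$ preserves $N_0$ and $N_1$.

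By Proposition \ref{prop:adm} and Lemma \ref{lem:simple}, each $\chi\in\fp^{1,-1}$ is the $V$-component of an admissible form $\alpha$ whose $H'$-component vanishes on the fibres. We choose $\alpha$ linearly in $\chi$. By averaging, $\alpha$ is invariant when $\chi$ is. Proposition \ref{prop:glue} then gives
\[
\cF^0H_1(X_\alpha)=(1-\bar\chi)\,\cF^0H_1(X).
\]
It also shows that the variation of $X_\alpha$ is $H'\oplus V_\alpha$, where $V_\alpha$ is $V$ with the structure induced from $H_1(X_\alpha)$. Since $V/(K\cap V)$ is polarizable, $\fp$ maps $V$ into $K\cap V$. This proves the last assertion.

We have $\fp_\CC=\fp^{-1,1}\oplus\cF^0\fp$. So for $u\in\exp(\fp_\RR)$ near $1$, we can write $u\cF^0=(1-\bar\chi)\cF^0$ for a unique small $\chi\in\fp^{1,-1}$. This $\chi$ is invariant if $u$ commutes with $\Gamma$. Let $h$ be the Hodge structure of $H_1(X)$, viewed as a representation of the Deligne torus. It suffices to find such elements $u$, arbitrarily near $1$, for which $uhu^{-1}$ is polarizable.

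Write the Mumford--Tate group of $h$ as $L\ltimes U_1$, where $U_1$ is the image of $U$ and $L$ is a Levi subgroup over $\QQ$. The image of $h$ is a torus, so some $u_0\in U_1(\RR)$ conjugates it into $L_\RR$. Choose $q\in U_1(\QQ)$ near $u_0$, and put $u_1=q^{-1}u_0$. Then $h_1=u_1hu_1^{-1}$ factors through $q^{-1}Lq$ and has the same projection to the reductive quotient as $h$. Hence $h_1$ is semisimple, with the same composition factors as $h$. The group $\Gamma$ acts by automorphisms of $h$, so it commutes with $u_1$. If $\fq=0$, take $u=u_1$.

Otherwise $h_1$ is the direct sum of a polarizable structure and a $\Gamma$-stable copy $S_1$ of $S$. Since $u_1$ preserves $N_0$ and $N_1$, the first summand contains $N_0$, and $S_1\subset N_1$. Thus $\End(S_1)\subset\fq$.

Choose a $\Gamma$-invariant Hermitian form for the complex structure $I$ of $S_{1,\RR}$. Approximate its imaginary part by an invariant rational symplectic form. Polar decomposition gives an invariant complex structure $I'$ near $I$ that is polarized by this form. Let $u_2$ be $(1-I'I)/2$ on $S_{1,\RR}$ and the identity on the other summand. It is near $1$, commutes with $\Gamma$, and conjugates $I$ to $I'$. Then $u=u_2u_1$ has the required properties.
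\end{proof}

\subsection{Deforming the torsor}\label{ss:torsor}

\begin{prop}\label{prop:torsor}
If $H$ is polarizable, then $f$ is approximable by deformations that do not change $H$.
\end{prop}

\begin{proof}
We work in case (II), and may assume that $\dim B>0$. Let $E\subset H^2(X)$ be the Hodge substructure of classes whose restriction to $F$ is a multiple of $\lambda$. Since $E/\fu E$ is semisimple, $\lambda$ lifts to a class $c\in E$ which is a Hodge class modulo $\fu E$. Subtract a suitable rational element of $\fu E$ and average over $\Gamma$. This makes $\sigma=c^{2,0}$ invariant and as small as we like. Since $\sigma\in(\fu E)^{2,0}$, the form $\alpha=\alpha_\sigma$ is admissible by Proposition \ref{prop:adm}. We show that the deformation $X_\alpha$ of Remark \ref{rem:base} is Moishezon.

Let $C\subset B$ be a general complete intersection curve of large degree. Let $X_C$ and $X_{\alpha,C}$ be its smooth preimages. It suffices to prove that $X_{\alpha,C}$ is Moishezon. Two general points of $X_\alpha$ are then joined by a curve, and a compact K\"ahler manifold with this property is projective \cite{C81}.

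Put $m=\int_F\lambda^g$. For a holomorphic $2$-form $\sigma'$ on $X_C$ vanishing on the fibres, we claim that
\begin{equation}\label{eq:pairing}
\int_{X_C}c^g\wedge\sigma'=-m\int_C\lambda(\alpha_{\sigma'}\wedge\bar\alpha_\sigma).
\end{equation}
Write locally $\sigma=dz\wedge\eta$ and $\sigma'=dz\wedge\eta'$, with $\eta=\lambda(v,\cdot)$ and $\eta'=\lambda(v',\cdot)$ on the fibres. As $\sigma\wedge\sigma'=0$, the only contribution is
\[
g\,(c^{1,1})^{g-1}\wedge\bar\sigma\wedge\sigma'=dz\wedge d\bar z\wedge g\,(c^{1,1})^{g-1}\wedge\bar\eta\wedge\eta'.
\]
Contracting the identity $\lambda^g\wedge\eta'=0$ with $\bar v$ on the torus gives $g\int_F\lambda^{g-1}\wedge\bar\eta\wedge\eta'=-m\lambda(v',\bar v)$. This proves \eqref{eq:pairing}.

Take a partition of unity $(\rho_b)$ on $C$, subordinate to $(U_b)$ and constant near each point of $C\setminus B^\circ$. Put
\[
k=\sum_b\rho_b\bar h_b,\qquad w_b=\bar h_b-k=\sum_{b'}\rho_{b'}v_{bb'} .
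\]
The maps $\exp(w_b)$ patch to a diffeomorphism $\Psi:X_C\to X_{\alpha,C}$ which is holomorphic on each fibre. Transport $c$ by $\Psi$, and let $\sigma'_\alpha$ be its $(2,0)$-part on $X_{\alpha,C}$. This form vanishes on the fibres, so it is invariant under the gluing maps. It therefore defines a holomorphic $2$-form $\sigma'$ on $X_C$. Put $\alpha'=\alpha_{\sigma'}$. By \eqref{eq:flow},
\[
\Psi^*\sigma'_\alpha=\sigma'+f^*\lambda\bigl(\alpha'\wedge(\bar\alpha-\nabla k)\bigr).
\]
The $h_b$ and $\alpha'$ are holomorphic in the canonical extension. So in flat frames the coefficients of $k$ and $\alpha'$ grow at most like powers of $\log|z|$ at the points of $C\setminus B^\circ$. Stokes' formula gives $\int_C\lambda(\alpha'\wedge\nabla k)=0$. With \eqref{eq:pairing} we obtain
\[
\int_{X_{\alpha,C}}c^g\wedge\sigma'_\alpha=-m\int_C\lambda(\alpha'\wedge\bar\alpha)+m\int_C\lambda(\alpha'\wedge\bar\alpha)=0 .
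\]
On the other hand, \eqref{eq:pairing} applied on $X_{\alpha,C}$ shows that this number is $-m\int_C\lambda(\alpha'\wedge\bar\alpha')$. As $\lambda$ is a polarization, $\alpha'=0$, and so $\sigma'_\alpha=0$.

Thus a multiple of $c$ is the class of a line bundle on $X_{\alpha,C}$. This line bundle is big on the general fibre over the projective curve $C$. Hence $X_{\alpha,C}$ is Moishezon.
\end{proof}

\subsection{Ruled fibres and K3 fibres}

We use two facts about an algebraic reduction $f:X\to B$.
\begin{enumerate}[(a)]
\item Every line bundle on $X$ has Iitaka dimension at most $0$ on the very general fibre \cite[Theorem 12.1]{Ue}.
\item There is no intermediate fibration $X\dto Q\to B$ in which $Q\to B$ has Moishezon general fibres of positive dimension and irregularity zero. Indeed, $Q$ would then be Moishezon \cite{F83,C85}.
\end{enumerate}

\begin{prop}\label{prop:ruled}
An algebraic reduction whose general fibre is a uniruled surface is approximable.
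\end{prop}

\begin{proof}
By (b), the relative Albanese reduction gives, after a modification, fibrations $X\to Y\to B$ by curves, with $Y$ a K\"ahler manifold. Since $Y$ is not Moishezon, it is elliptic over $B$ and has no multisection \cite{C81}. The critical values of $X\to Y$ therefore do not dominate $B$. So $F$ is a $\PP^1$-bundle over an elliptic curve.

Apply (a) to $-K_X$. By Atiyah's classification, the very general $F$ is either $\PP(\cO\oplus L)$ with $L$ of degree zero and infinite order, or the projectivization of the non-split extension of $\cO$ by $\cO$. In both cases the identity component $G_b$ of the automorphism group is commutative and has an open free orbit. It is an extension of the elliptic curve by $\GG_m$ or by $\GG_a$.

Put $Y\to B$ in the situation of Paragraph \ref{ss:vhs}, case (II), and let $\widetilde H$ be the local system $H_1(G_b)$. Its flat sections define commuting vertical fields on $X$ outside a simple normal crossing divisor $\Sigma$. After a base change its local monodromies are unipotent. The construction of $X_\alpha$, Remark \ref{rem:base}, the reduction to good position and the proof that $P\subset\cV_D$ use only these properties. They apply with $\widetilde H$ in place of $H$, taking for $e_k$ a meromorphic basis of $f_*T_{X/B}$.

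Let $c\in H^2(Y)$ restrict to $\lambda$, let $\xi\in\fu_\CC$, and put $\sigma=(\xi c)^{2,0}$. We claim that $\alpha_\sigma$ has a canonical lift $\tilde\alpha_\sigma$, with coefficients in $\widetilde H$, which is admissible on $X$.

In the $\GG_a$ case, $\widetilde H=H$. The proofs of Propositions \ref{prop:poles} and \ref{prop:adm} apply, with the difference map and the class $\theta$ pulled back from $Y$.

In the $\GG_m$ case, a further base change separates the two boundary sections. The normal bundle of one of them extends to a line bundle $L$ on $Y$, of degree zero on the fibres. It defines a meromorphic section $\nu$ of $J$. Locally on $B^\circ$, and up to the sign of $\nu$, the group $G_b$ is the quotient of $\CC^2$ by the periods
\[
\epsilon_0=(0,1),\qquad\epsilon_1=(1,0),\qquad\epsilon_\tau=(\tau,\nu).
\]
The line $\cF^0\widetilde H$ is spanned by $\epsilon=\epsilon_\tau-\tau\epsilon_1-\nu\epsilon_0$ and maps isomorphically to $\cF^0H$. This defines $\tilde\alpha_\sigma=\beta\,\epsilon$, with $\beta$ a local $1$-form on $B^\circ$.

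At a general point of a divisor $\{z=0\}$ of $X$, the functions $\tau$ and $\nu$ are holomorphic up to rational multiples of $\log z/2\pi i$, by Tate's uniformization. So $\epsilon$ extends to a non-vanishing section of the canonical extension, and $\tilde\alpha_\sigma$ is holomorphic on $X$.

Next we show that $\tilde\alpha_\sigma$ is closed. Since $\alpha_\sigma$ is closed, $\nabla\tilde\alpha_\sigma=\beta\wedge d\nu\;\epsilon_0$. The form $\beta\wedge d\nu$ is a non-zero constant multiple of $\tr_\nu^*\sigma-\sigma$, where $\tr_\nu$ is the translation by $\nu$ on $Y$. The classes $\tr_\nu^*c-c$ and $c_1(L)$ vanish on the fibres. Their Leray classes in $H^1(B^\circ,H^\vee)$ are non-zero rational multiples of the class of $\nu$. By strictness, $\tr_\nu^*c-c$ is therefore a combination of $c_1(L)$, vertical divisors and a class from $H^2(B)$. All these are killed by $\xi$. Hence $\tr_\nu^*\sigma=\sigma$, and $\tilde\alpha_\sigma$ is closed.

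Finally let $D$ be in good position. If $J$ degenerates along $\Delta$, the residue of $\nabla$ does not kill $\epsilon$. Then $\tilde\alpha_\sigma$, being closed, pulls back to zero on $D$. Otherwise the groups $G_b$ extend across the general point of $\Delta$, and $\Lambda_b=H_1(G_b)$. Take the difference with a local section, and multiply it by a suitable power of $t\in\GG_m$. This maps each component of $D_b$ meromorphically to $G_b$ and induces $\gamma\mapsto v_\gamma$. So $P$ is a mixed Hodge substructure, and Corollary \ref{cor:criterion} holds. Modulo $W_{-2}=\QQ\epsilon_0$, the proof of Proposition \ref{prop:adm} is unchanged. This proves the claim.

Now choose $c$ on $Y$ as in the proof of Proposition \ref{prop:torsor}, and put $\sigma=c^{2,0}$. By the claim and linearity, $\tilde\alpha_\sigma$ is admissible. The gluing fields descend to $Y$, because $X\to Y$ is proper with connected fibres. So the deformation of $X$ maps onto the deformation $Y_{\alpha_\sigma}$ of $Y$, with general fibre $\PP^1$. We have shown that $Y_{\alpha_\sigma}$ is projective, so the deformation of $X$ is Moishezon.
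\end{proof}

\begin{prop}\label{prop:K3}
Let $S$ be a K3 surface with $a(S)=0$. Let $Y\to B$ be the identity or an elliptic fibration, with $\Gamma$ acting on $S$ and on $Y\to B$. If $X$ is equivariantly bimeromorphic over $B$ to $S\times Y$, then $f$ is approximable.
\end{prop}

\begin{proof}
By Lemma \ref{lem:descent} and Hironaka's Chow lemma, we may assume that $X$ is the functorial resolution of the blow-up of an invariant ideal $\cI$ on $S\times Y$. The lattice $\NS(S)$ is negative definite, and $S$ contains finitely many curves, which form an ADE configuration.

We first show that an irreducible subvariety $Z\subset S\times Y$ dominating $S$ is a product $S\times Z'$. If not, $Z$ is generically finite over its image in $Y$, since $S$ has only finitely many curves. Algebraic codimension does not increase when passing to a subvariety of a manifold or to an image \cite[Theorem 3.8]{Ue}. So $\delta(S)\le\delta(Z)\le\delta(Y)\le1$, a contradiction.

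Let $\Theta\subset S$ be the union of all the curves and a finite invariant set. Choose it to contain the images of those associated varieties of $\cO/\cI$ that do not dominate $S$. We claim that, over $S\setminus\Theta$, the ideal $\cI$ is pulled back from $Y$.

For $y\in Y$ and $n\ge1$, the image of $\cI$ in $\cO_S\otimes\cO_Y/\mathfrak m_y^n$ defines a meromorphic map from $S$ to a Grassmannian. This map is constant. Let $\partial$ be a vector field on a ball $\Omega\subset S\setminus\Theta$. By Krull's intersection theorem, $\partial\cI\subset\cI$ at $(s,y)$ for very general $s\in\Omega$. So the support of $(\cI+\partial\cI)/\cI\subset\cO/\cI$ contains no set $\Omega\times\{y\}$. But this support is a union of components of associated varieties, which are products with $\Omega$. It is therefore empty. Thus $\cI$ is stable under all such $\partial$, and the claim follows.

The group $\Gamma$ fixes the symplectic form of $S$. Otherwise $H^2(S)^\Gamma$ would be of type $(1,1)$ and would contain a rational K\"ahler class. So $\Gamma$ acts trivially on $\NS(S)^\perp$, and it acts on the deformations $S_t$ along which $\NS(S)$ stays algebraic. The periods of these deformations fill an open subset of the period domain of $\NS(S)^\perp$. This lattice has three positive directions, so the projective $S_t$ are dense.

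The curves persist in $S_t$ and contract to Du Val singularities of constant type. Near each point of the image of $\Theta$, the contracted family is a finite quotient of a smooth family. Cartan's linearization trivializes it, together with the action of the stabilizer. Hence $(S_t)$ is equivariantly trivial near $\Theta$.

By the claim, $\cI$ extends to an invariant ideal on the family $(S_t\times Y)$ which is locally a product. Blowing it up and resolving functorially gives a deformation $X_t$ of $f$, with $X_t$ bimeromorphic to $S_t\times Y$. When $S_t$ is projective, either $X_t$ is projective, or it is an elliptic fibration over $S_t\times B$ and Proposition \ref{prop:torsor} applies. So $f$ is a limit of approximable fibrations.
\end{proof}

\begin{lem}\label{lem:classif}
Let $f$ be an algebraic reduction whose general fibre is non-uniruled, of dimension one, two or three. After a Galois modification, either the general fibre is bimeromorphic to a torus, or $f$ is as in Proposition \ref{prop:K3}.
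\end{lem}

\begin{proof}
A non-uniruled compact K\"ahler manifold of dimension at most three has a terminal minimal model with semiample canonical class \cite{HP,CHP}. By (a), the very general fibre $F$ therefore has a minimal model $F_{\min}$ with torsion canonical class. By the decomposition theorem \cite{BGL}, $F_{\min}$ has a quasi-\'etale cover of one of four types: a torus, a K3 surface, the product of a K3 surface and an elliptic curve, or an irreducible Calabi--Yau threefold. The K3 factors are smooth, since terminal threefolds have isolated singularities. Further quasi-\'etale covers are of the same type. Fix a type and a degree $k$ of the cover that occur for a non-meagre set of points of $B$.

\smallskip
\emph{Spreading out the cover.} The divisors contracted by $F\dto F_{\min}$ are the components of the pluricanonical divisor of $F$. They are cut out on the general fibre by an invariant divisor $\Xi\subset X$. The quasi-\'etale covers of $F_{\min}$ correspond to the finite \'etale covers of $F^\circ=F\setminus\Xi$.

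Choose an Artin neighbourhood $B^\circ\subset B$ over which $X^\circ=f^{-1}(B^\circ)\setminus\Xi$ is a fibre bundle. As $B^\circ$ is aspherical, the sequence
\[
1\to\pi_1(F^\circ)\to\pi_1(X^\circ)\to\pi_1(B^\circ)\to1
\]
is exact. Let $N$ be the intersection of the subgroups of index $k$ in $\pi_1(F^\circ)$. The group $\pi_1(B^\circ)$ is an iterated extension of finitely generated free groups, so its extensions by finite groups are residually finite \cite[I.2.6]{Se}. Hence some finite index subgroup of $\pi_1(X^\circ)$ meets $\pi_1(F^\circ)$ in $N$.

The corresponding cover extends over $X$ by the theorem of Grauert and Remmert. Its Galois closure over $X/\Gamma$ is still \'etale over $F^\circ$. After the associated Galois modification, $f$ is still an algebraic reduction, and a non-meagre set of its fibres are bimeromorphic to varieties of the chosen type.

\smallskip
\emph{The four types.} For tori there is nothing more to prove. In the Calabi--Yau case all smooth fibres have $h^{1,0}=h^{2,0}=0$, so they are projective, and (b) excludes this case. For K3 surfaces put $Q=X$ and $Y=B$.

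For products, let $Y$ be the relative Albanese reduction. The elliptic curves of the product are canonical, being the leaves of the kernel of the holomorphic $2$-form of the fibre. The relative cycle space has countably many components, and they are compact. So these curves are the fibres of an equivariant meromorphic map $X\dto Q$ over $B$, and $X$ is bimeromorphic to $Q\times_BY$.

In both remaining cases we take smooth K\"ahler models of $Q$ and $Y$. The general fibre of $Q\to B$ is bimeromorphic to a K3 surface. By (b), applied to the relative algebraic reduction of $Q$ \cite{F83}, the very general fibre has algebraic dimension zero.

Some holomorphic $2$-form on $Q$ is non-zero on the fibres. Otherwise the image of $H^2(Q)$ in the cohomology of a fibre would contain a rational K\"ahler class. So the period is locally constant, and by the Torelli theorem all general fibres are bimeromorphic to a single K3 surface $S$. Since $\mathrm{Aut}(S)$ is countable, the graphs of these bimeromorphic maps fill a component of the relative cycle space which is generically finite over $B$. After a base change, $Q$ is bimeromorphic to $S\times B$. Again by countability, $\Gamma$ acts diagonally on this product. Thus $X$ is equivariantly bimeromorphic to $S\times Y$.
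\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem \ref{th:tori}]
By Lemma \ref{lem:descent} and Propositions \ref{prop:fibres} and \ref{prop:torsor}, $f$ is approximable. Along the approximations, $K$ remains a subvariation and $H/K$ is unchanged.

Fix a small ball in $B^\circ$. Let $\mathcal Z\subset\Def(f)$ be the analytic subset of parameters for which, over this ball, $K$ is a subvariation with the same quotient as for $f$. Every member over $\mathcal Z$ satisfies the hypotheses of the theorem. Over the ball, its own minimal subvariation with polarizable quotient is contained in $K$. So the approximations just constructed for that member stay in $\mathcal Z$. Hence the projective members are dense in $\mathcal Z$. Take for $T$ a polydisc in a resolution of $\mathcal Z$, centred at a point above $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:small}]
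The hypothesis holds for all small deformations of $f$, since uniruledness is invariant under K\"ahler deformations \cite{F81}. It is therefore enough to show that $f$ is approximable. The projective members are then dense in $\Def(f)$, and we conclude by resolving as above.

By Lemma \ref{lem:descent} we may replace $f$ by a holomorphic model of the algebraic reduction of $X$, which again satisfies the hypothesis. If its fibres are points, $X$ is projective. They are not rational curves, by (b). If they are uniruled surfaces, apply Proposition \ref{prop:ruled}. In all other cases Lemma \ref{lem:classif} reduces us to Theorem \ref{th:tori} or to Proposition \ref{prop:K3}.
\end{proof}

\subsection{Optimality}\label{ss:examples}

The first example is Voisin's \cite{V04}, spread over a base. Let $A$ be a two-dimensional torus with an endomorphism $\phi$ whose characteristic polynomial has Galois group $\mathfrak S_4$ and no real root. No abelian surface has such an endomorphism, and $a(A)=0$. Let $B$ be any projective manifold of positive dimension. Blow up $A\times A\times B$ along
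\[
A\times0,\qquad0\times A,\qquad\text{the diagonal},\qquad\text{the graph of }\phi,
\]
placed in four distinct fibres over $B$. The resulting fibration $X\to B$ has a four-dimensional torus as general fibre, and $\delta(F)=\delta(X)=4$. It is not uniruled if $B$ is not.

The exceptional divisors persist in small deformations $X_t$. So the first homology groups of the four subtori remain Hodge substructures of $H_1(X_t)$. It follows that $\phi$ is an endomorphism of the first one, which is thus not polarizable. No $X_t$ is projective.

The second example concerns non-projective bases. Let $A_1$ and $A_2$ be non-algebraic two-dimensional tori containing the same elliptic curve $E$. Put $A=A_1\times A_2$ and $B=A/E$, with $E$ embedded diagonally. Let $X$ be obtained from $A$ by blowing up the origin and then the strict transforms of $A_1$ and $A_2$. The general fibre of $X\to B$ is $E$.

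In a small deformation over $B$, each $H_1(A_i)$ remains a Hodge substructure. It injects into $H_1(B)$, so its Hodge structure does not change. Hence $X_t$ is bimeromorphic to $A$ over $B$. A multisection would give a divisor on $A$ of positive degree on $E$, and so a homomorphism $A\to E$ that is non-zero on the diagonal. Then some $A_i$ would be isogenous to a product of elliptic curves, which is absurd. So no small deformation of $X\to B$ has a multisection, in contrast with the smooth case treated in \cite{Cla}.

\end{document}
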